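\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Eu}{\operatorname{Eu}}

\title{Character sums over subspaces of finite fields\\ below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q=Q^n$ and let $\chi$ be a non-trivial multiplicative character of $\mathbb{F}_q$. The classical bound for the sum of $\chi$ over an affine $\mathbb{F}_Q$-subspace $V$ is non-trivial only when $|V|>q^{1/2}$. We obtain a power saving when $|V|\geq q^{\eta}$, for any $\eta>0$ and uniformly in $n$, provided that $Q$ exceeds a constant depending only on $\eta$. The only exceptions are subspaces that concentrate on a dilate of a subfield on which $\chi$ is trivial. In fixed, sufficiently large characteristic we deduce two results for sets of size $q^\eta$ that do not concentrate on copies of subfields. The Paley graph conjecture holds when one of the two sets has small doubling, and its analogue with sufficiently many summands holds with no doubling assumption.
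\end{abstract}

\section*{Preliminary notation}
\begin{itemize}
\item $k$ is a field of order $Q$ and characteristic $p$, and $F$ is its extension of degree $n$ and order $q=Q^n$.
\item A \textbf{subspace} of $F$ is a $k$-subspace, and an \textbf{affine subspace} is a coset of one. A \textbf{subfield} of $F$ always contains $k$.
\item $\chi$ is a non-trivial character of $F^\times$. Characters of the unit group of a ring are extended by zero.
\item $I=\mathbb{Z}/n\mathbb{Z}$. A \textbf{$\delta$-random} set contains each element independently with probability $\delta$.
\item $f\ll g$ and $f=O(g)$ mean $|f|\leq Cg$, with $C$ depending only on the subscripts shown.
\end{itemize}

\section{Introduction}

\subsection{Character sums}
A multiplicative character should not correlate with additive structure. The best-known form of this expectation is the \textbf{Paley graph conjecture} (see \cite{CG}), which predicts that
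\begin{equation}\label{eq:paley}
\Big|\sum_{a\in A}\sum_{b\in B}\chi(a+b)\Big|\ll_\eta q^{-\delta(\eta)}|A||B|\qquad\text{when }|A|,|B|\geq q^{\eta}.
\end{equation}
It is usually stated for prime fields, and in other fields one has to exclude examples that come from subfields.

The first test of \eqref{eq:paley} is the case in which the sets have as much additive structure as possible. In a prime field these sets are intervals, and the test includes Vinogradov's conjecture on the least quadratic non-residue. When $Q$ is fixed and $n$ grows they are affine subspaces. The problem is then to find cancellation in $\sum_{x\in V}\chi(x)$ for an affine subspace $V$ of dimension $\eta n$. That problem is the subject of this paper.

\subsection{Known bounds}
Expanding in additive characters gives the P\'olya--Vinogradov bound $|\sum_{x\in V}\chi(x)|\leq q^{1/2}$, which says nothing when $\dim V\leq n/2$. This barrier is the reason that Swaenepoel \cite{Sw} can prescribe up to about half of the coordinates of a square, or of a primitive element, in an arbitrary basis.

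Smaller subspaces have been treated in two situations. The first is when $Q$ is large compared with $n^2$. Katz \cite{Ka89} bounds the sum over a line $z+k$ with $k(z)=F$ by $(n-1)Q^{1/2}$, and Reis \cite{Re} derives bounds for affine subspaces from this. The second is when $V$ is a translate of the span of $1,z,\ldots,z^{d-1}$, that is, a short interval of polynomials. Here Sawin and Shusterman \cite{SS} obtain a power saving for $d\geq\eta n$ once $Q$ is large in terms of $\eta$. Their theorem is the closest earlier result to ours. For a general subspace of dimension at most $n/2$, with $Q$ fixed and $n\to\infty$, we know of no earlier bound of the form $o(|V|)$.

Partial results on \eqref{eq:paley} in prime fields also stop at a fixed exponent. Chang \cite{Ch} treats sets larger than $p^{4/9+\epsilon}$ when one of them has small doubling, and Volostnov \cite{Vo} lowers the exponent to $1/3$. Hanson \cite{Ha} obtains a saving of $o(1)$ for three arbitrary summand sets whose sizes are of order $p^{1/2}$.

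\subsection{Bounds over general subspaces}
The exponent $1/2$ cannot be lowered without a hypothesis on $V$. If $n$ is even and $p$ is odd, then every element of the subfield of order $q^{1/2}$ is a square in $F$.

Jones \cite{Jo} met the same obstruction for point-line incidences. Building on work of Katz and Shen \cite{KS}, he introduced \emph{antifields}, which are sets having small intersection with every affine copy of a large subfield. He made the condition usable through the following principle: if the ratios of differences, or the cross ratios, of a set lie in a subfield, then the set is tied to a copy of that subfield. An algebraic hypothesis can therefore exclude a geometric degeneracy.

A similar principle appears here for a different geometric object. As in \cite{SS}, a sum over $V$ is a complete sum over the complement of an arrangement of hyperplanes, which are defined by the conjugates $x,x^Q,\ldots,x^{Q^{n-1}}$. For a short interval these hyperplanes are in general position, but for a general subspace they can be far from it. However, two conjugates are proportional on a set only if the ratios of that set lie in a proper subfield. We show that ruling out this one degeneracy is enough.

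\subsection{Results}
We use a variant of Jones's definition in which intersections are measured against the size of the set.

\begin{definition}[Antifields]
Let $0<\eta\leq1$. A set $A\subseteq F$ is an \textbf{$\eta$-antifield} if $|A|\geq q^\eta$ and
$$|A\cap(aK+b)|\leq q^{-\eta}|A|$$
for every proper subfield $K$ of $F$ and all $a,b\in F$.
\end{definition}

When $n$ is prime, every set with at least $Qq^\eta$ elements is an $\eta$-antifield.

\begin{theorem}\label{thm:main}
Let $0<\eta\leq 1$ and $\gamma=2^{-29}\eta^6$. Let $g\in F[T]$ be squarefree of degree $D$, and let $\xi$ be a non-trivial character of $(F[T]/g)^\times$. If $Q\geq(D/\gamma)^4$ and the affine subspace $V\subseteq F$ is an $\eta$-antifield, then
$$\Big|\sum_{x\in V}\xi(x-T)\Big|\leq 4q^{-\gamma}|V|.$$
\end{theorem}

Taking $g=T$ gives the sum of $\chi(x)$. Composing $\chi$ with norms gives the sum of $\chi(f(x))$ for any polynomial $f$ with $D$ distinct roots, provided that some root has multiplicity not divisible by the order of $\chi$.

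We do not treat small base fields such as $\mathbb{F}_2$, and we do not prove \eqref{eq:paley} for two arbitrary sets. In the generality of Theorem \ref{thm:main}, some lower bound on $Q$ is necessary. To see this, let $Q=p$ be odd, let $n\geq4$ be a power of two, and let $K$ be the subfield of index two. Take $f(x)=x^p-ax$ with $a\notin K$, and put $V=f^{-1}(K)$. Then $|V|\geq q^{1/2}$. For $b\neq0$ and $y\in K$, the condition $f(by)\in K$ is a non-trivial equation of the form $\alpha y^p=\beta y$, so $V$ is a $\frac14$-antifield. Yet $f(x)$ is a square for every $x\in V$.

Before proving the theorem we give four consequences. The first applies to every subspace, and shows that the only obstruction is the obvious one: $\chi$ is constant on $aK^\times$ whenever it is trivial on $K^\times$.

\begin{corollary}[Arbitrary subspaces]\label{cor:all}
Let $0<\eta\leq1$, $\gamma_1=2^{-42}\eta^7$ and $Q\geq\gamma_1^{-4}$. Every affine subspace $V$ with $|V|\geq q^\eta$ satisfies
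$$\Big|\sum_{x\in V}\chi(x)\Big|\leq 4q^{-\gamma_1}|V|+\frac2\eta\max_{K,a}|V\cap aK|.$$
The maximum is over $a\in F$ and subfields $K$ with $\chi$ trivial on $K^\times$, and is zero if there are none.
\end{corollary}

\begin{proof}
Let $V_0=V-V$. Choose any subfield $K$ and $a\neq0$ so as to maximise $\dim(V_0\cap aK)-\frac\eta2[K:k]$. Put $W=a^{-1}V_0\cap K$ and $m=[K:k]$. Comparison with $F$ gives $m\geq\dim W\geq\eta n/2$. Comparison with a proper subfield $K'$ of $K$ gives $\dim(W\cap bK')\leq\dim W-\eta m/4$ for all $b\in K^\times$. So $W$ is an $\frac\eta4$-antifield in $K$.

Partition $V$ into sets $a(z+W)$. If $\chi$ is non-trivial on $K(z)^\times$, apply Theorem \ref{thm:main} in $K$, taking $g$ to be the minimal polynomial of $-z$, which has degree at most $2/\eta$. The sum over $a(z+W)$ is then at most $4q^{-\gamma_1}|W|$ in absolute value. Every other part lies in $aK(z)$ with $\chi$ trivial on $K(z)^\times$, and there are at most $2/\eta$ fields between $K$ and $F$.
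\end{proof}

\begin{corollary}[Primitive elements]
Let $Q\geq\gamma^{-4}$, and let $q$ be sufficiently large in terms of $\eta$. Then every affine subspace that is an $\eta$-antifield contains a generator of $F^\times$. In particular, if $n$ is prime, one may prescribe any $\lfloor(1-\eta)n\rfloor-1$ coordinates of a generator in any basis of $F$ over $k$.
\end{corollary}

\begin{proof}
The indicator function of the generators is
$$\frac{\varphi(q-1)}{q-1}\sum_{e\mid q-1}\frac{\mu(e)}{\varphi(e)}\sum_{\operatorname{ord}\chi'=e}\chi'.$$
Sum this over $V$, ignoring the factor in front. The term $e=1$ gives at least $|V|-1$. Each other term is at most $4q^{-\gamma}|V|$ in absolute value, and $q-1$ has $O_\eta(q^{\gamma/2})$ divisors.
\end{proof}

In the last two corollaries $k=\mathbb{F}_p$. We put $c=2^{-29}(\eta/2)^6$ and assume that $p\geq(2/c)^4$. We use the polynomial Freiman--Ruzsa theorem \cite{GGMT}: if $A\subseteq\mathbb{F}_p^n$ and $|A+A|\leq M|A|$, then $A$ is covered by $(2M)^{O(p^3)}$ cosets of a subspace of size at most $|A|$.

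\begin{corollary}[The Paley graph conjecture with small doubling]\label{cor:two}
There is $\delta=\delta(\eta,p)>0$ such that if $A$ is an $\eta$-antifield with $|A+A|\leq q^\delta|A|$, and $B\subseteq F$ is any set with $|B|\geq q^\eta$, then
$$\Big|\sum_{a\in A}\sum_{b\in B}\chi(a+b)\Big|\ll_{\eta,p}q^{-\delta}|A||B|.$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $D=2$ to $\chi(x+b)\overline\chi(x+b')$ for $b\neq b'$. For every affine subspace $V$ that is an $\frac\eta2$-antifield, this gives
\begin{equation}\label{eq:second}
\sum_{x\in V}\Big|\sum_{b\in B}\chi(x+b)\Big|^2\leq5q^{-c}|V||B|^2.
\end{equation}
We also note the following.
\begin{itemize}
\item[$(*)$] If a coset of a subspace $W$ contains at least $q^{-\eta/2}|A|$ points of an $\eta$-antifield $A$, then every coset of $W$ is an $\frac\eta2$-antifield.
\end{itemize}
Indeed $|W|\geq q^{\eta/2}$. For a proper subfield $K$, each coset of $W\cap aK$ contains at most $q^{-\eta}|A|$ points of $A$, so $W\cap aK$ has index at least $q^{\eta/2}$ in $W$.

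If $\delta$ is small and $q$ is large, then $A$ is covered by at most $q^{c/2}$ cosets of a subspace $W$ with $|W|\leq|A|$. By $(*)$, the bound \eqref{eq:second} holds on each of them. By Cauchy--Schwarz, the square of the sum to be estimated is at most $5q^{-c/2}|A|^2|B|^2$ in absolute value.
\end{proof}

\begin{corollary}[Three or more summands]\label{cor:many}
There is $\kappa=\kappa(\eta,p)>0$ with the following property. For each $m\geq3$ there is $\delta=\delta(\eta,p,m)>0$ such that any $\eta$-antifields $A_1,\ldots,A_m$ with $|A_1||A_m|\geq q^{1-(m-2)\kappa}$ satisfy
$$\Big|\sum_{a_1\in A_1,\ldots,a_m\in A_m}\chi(a_1+\cdots+a_m)\Big|\ll_{\eta,p,m}q^{-\delta}|A_1|\cdots|A_m|.$$
\end{corollary}

So three summands already give a power saving below the square-root barrier, and for $m\geq2+1/\kappa$ the condition on $|A_1||A_m|$ disappears.

\begin{proof}
We may assume that $q$ is large. Let $E(A,Z)$ be the number of solutions of $a+z=a'+z'$ with $a,a'\in A$ and $z,z'\in Z$. Suppose that $A,Z\subseteq F$ are non-empty and
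\begin{equation}\label{eq:energy}
E(A,Z)\geq q^{-3\kappa}|A|^2|Z|.
\end{equation}
For any $\epsilon>0$, the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35]{TV} gives a number $M\ll_\epsilon q^{\epsilon+O_\epsilon(\kappa)}$ and a set $H$ with $|H+H|\leq M|H|$, such that one translate of $H$ contains at least $|A|/M$ points of $A$ and one contains at least $|H|/M$ points of $Z$. Apply \cite{GGMT} to $H$, choosing $\epsilon$ and then $\kappa$ small. We obtain a subspace $W$ with one coset containing at least $q^{-c/2}|A|$ points of $A$, and one containing at least $q^{-c/2}|W|$ points of $Z$. So if $A$ is an $\eta$-antifield, then \eqref{eq:energy} and $(*)$ force $Z$ to have density at least $q^{-c/2}$ in an affine subspace that is an $\frac\eta2$-antifield.

Let $\delta=\min\{\kappa/3,\,c/(4m)\}$, and define
\begin{align*}
Z_1&=\Big\{x:\Big|\sum_{a\in A_1}\chi(x+a)\Big|\geq q^{-\delta}|A_1|\Big\},\\
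Z_j&=\big\{x:|(x+A_j)\cap Z_{j-1}|\geq q^{-\delta}|A_j|\big\}\qquad(2\leq j<m).
\end{align*}
By \eqref{eq:second} and induction, $Z_j$ has density at most $5q^{(j+1)\delta-c}<q^{-c/2}$ in every affine subspace that is an $\frac\eta2$-antifield. If $|Z_j|>q^{-2\kappa}|Z_{j-1}|$, then Cauchy--Schwarz gives
$$E(A_j,Z_j)\geq\frac{(q^{-\delta}|A_j||Z_j|)^2}{|Z_{j-1}|}\geq q^{-3\kappa}|A_j|^2|Z_j|,$$
which we have just excluded. Also $\sum_{x\in F}|\sum_{a\in A_1}\chi(x+a)|^2\leq q|A_1|$, so $|Z_1|\leq q^{1+2\delta}/|A_1|$. Therefore
$$|Z_{m-1}|\leq q^{1+2\delta-2(m-2)\kappa}/|A_1|\leq q^{-\delta}|A_m|.$$
By induction on $j$, if $x\notin Z_j$ then the average of $\chi(x+a_1+\cdots+a_j)$ has absolute value at most $jq^{-\delta}$. Taking $j=m-1$ and averaging over $x\in A_m$ bounds the full average by $mq^{-\delta}$.
\end{proof}

\section{Structure for proving Theorem \ref{thm:main}}

Fix $V$ as in the theorem, and put $V_0=V-V$ and $d=\dim V_0$. The $k$-linear maps $V_0\to F$ form an $F$-vector space $V_0^*$ of dimension $d$. It contains the maps $w_i(x)=x^{Q^i}$ for $i\in I$. For $X\subseteq I$ define
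$$\langle X\rangle=\operatorname{span}_F\{w_i:i\in X\},\qquad r(X)=\dim_F\langle X\rangle.$$

The P\'olya--Vinogradov bound is non-trivial when $2r(I)>|I|$. The first component of the proof finds a set $S\subseteq I$ such that $2r(X)-|X|$ is large for every $X\supseteq S$ whose rank is close to that of $S$. The second shows that this local form of the P\'olya--Vinogradov condition is enough for cancellation.

\subsection{The first component: From antifields to independence of conjugates}

The map $\phi(w)=w^Q$ is a semilinear bijection of $V_0^*$, with $\phi^n=1$ and $\phi(w_i)=w_{i+1}$. In particular $r$ is invariant under translations of $I$. The antifield hypothesis is used only through the following lemma.

\begin{lemma}\label{lem:key}
Let $w=w_0$, or let $w=w_0-cw_s$ with $c\in F$ and $s\in I\setminus\{0\}$. Then an $F$-subspace $N\subseteq V_0^*$ contains $\phi^i(w)$ for at most $\eta^{-1}\dim N$ values of $i\in I$.
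\end{lemma}

The lemma concerns relations between two conjugates. A random choice of $S$ turns it into control of relations of every length.

\begin{proposition}\label{prop:comb}
There is a set $S\subseteq I$ such that every $X$ with $S\subseteq X\subseteq I$ satisfies
$$\max\{r(X)-r(S),\ 2r(X)-|X|\}\geq4\gamma n.$$
\end{proposition}

\subsection{The second component: From independence of conjugates to vanishing cohomology}

We use \'etale cohomology over an algebraic closure $\overline k\supseteq F$, with coefficients in $\overline{\mathbb{Q}}_\ell$ for a prime $\ell\neq p$. A \textbf{Kummer sheaf} is a lisse rank one sheaf on $\Gm$ of finite order prime to $p$. We write $\cK(f)$ for the pullback of such a sheaf $\cK$ by an invertible function $f$.

The Weil restriction $\operatorname{Res}_{F/k}\Aff^1$ becomes $\Aff^I$ over $\overline k$, and an element $x\in F$ has coordinates $x_i=x^{Q^i}$. The set $V$ is the set of $k$-points of an affine-linear subvariety $\mathbf V$ of dimension $d$. The projection $\mathbf V_X$ of $\mathbf V$ to $\Aff^X$ has dimension $r(X)$.

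Let $\Sigma_i\subset\overline k$ be the set of $D$ roots of the polynomial obtained from $g$ by raising its coefficients to the power $Q^i$. Define
$$U_X=\mathbf V_X\cap\prod_{i\in X}(\Aff^1\setminus\Sigma_i),\qquad U=U_I.$$
No coordinate is constant on $\mathbf V$, so $U$ is the complement of at most $Dn$ hyperplanes in $\mathbf V$.

\begin{proposition}\label{prop:geom}
For each $i\in I$ let $\cL_i=\bigotimes_{\beta\in\Sigma_i}\cK_{i,\beta}(x-\beta)$, where the $\cK_{i,\beta}$ are Kummer sheaves and at least one of them is non-trivial for each $i$. Let $\cL$ be the restriction of $\boxtimes_{i\in I}\cL_i$ to $U$.
\begin{enumerate}
\item If $H^a(U,\cL)\neq0$, then every $S\subseteq I$ is contained in a set $X\subseteq I$ with
$$\max\{r(X)-r(S),\ 2r(X)-|X|\}\leq a.$$
\item We have $\dim H^a(U,\cL)\leq2(3Dn/a)^a$ for $1\leq a\leq d$, and $H^a(U,\cL)=0$ for $a>d$.
\end{enumerate}
\end{proposition}

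\paragraph{Proving Theorem \ref{thm:main} from the propositions}
Let $R=F[T]/g$. The Lang isogeny provides a lisse rank one sheaf on the torus $\operatorname{Res}_{R/k}\Gm$, of finite order prime to $p$, whose trace function on $R^\times$ is $\xi$ (see \cite[Sommes trig.]{SGA} or \cite{Ka89}). Over $\overline k$ the torus is a product of copies of $\Gm$, indexed by the $k$-algebra maps $R\to\overline k$. These maps correspond to the pairs $(i,\beta)$ with $\beta\in\Sigma_i$, and the sheaf becomes an external product of Kummer sheaves.

Choose a field factor $R'$ of $R$ on which $\xi$ is non-trivial. The sheaf on $\operatorname{Res}_{R'/k}\Gm$ has a non-constant trace function, so one of its Kummer factors is non-trivial. Frobenius permutes these factors transitively, so all of them are non-trivial. Every $k$-embedding of $F$ extends to $R'$, so there is a non-trivial factor for each $i$.

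Pull the sheaf back to $U$ by $x\mapsto x-T$, and let $\cL$ be the dual of the result. Then $\cL$ has the form required in Proposition \ref{prop:geom}. By the Grothendieck trace formula, the sum in the theorem is the alternating trace of Frobenius on $H_c^*(U,\cL^\vee)$. By Deligne's theorem \cite{De}, the eigenvalues on $H^j_c$ have absolute value at most $Q^{j/2}$. By Poincar\'e duality, $H_c^{2d-a}(U,\cL^\vee)$ has the same dimension as $H^a(U,\cL)$. Hence
$$\Big|\sum_{x\in V}\xi(x-T)\Big|\leq|V|\sum_{a\geq0}Q^{-a/2}\dim H^a(U,\cL).$$
Proposition \ref{prop:comb} and the first part of Proposition \ref{prop:geom} show that the terms with $a<4\gamma n$ vanish. For the remaining terms, $3Dn/a\leq D/\gamma\leq Q^{1/4}$. So the second part bounds the right-hand side by
$$2|V|\sum_{a\geq4\gamma n}Q^{-a/4}\leq4q^{-\gamma}|V|,$$
which proves the theorem.

\subsection{The remaining sections}
\begin{itemize}
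\item Section \ref{sec:key} proves Lemma \ref{lem:key}.
\item Section \ref{sec:comb} deduces Proposition \ref{prop:comb}.
\item Section \ref{sec:lemmata} states the standard facts about cohomology that we need.
\item Section \ref{sec:geom} proves Proposition \ref{prop:geom}.
\end{itemize}

\section{Proving Lemma \ref{lem:key}}\label{sec:key}

Let $t=\dim_k w(V_0)$. We first show that $t\geq\eta n$. If $w$ is injective, then $t=d\geq\eta n$. Otherwise $w=w_0-cw_s$, and its kernel contains some $y\neq0$. For any $x$ in the kernel, dividing $x=cx^{Q^s}$ by $y=cy^{Q^s}$ shows that the ratio $x/y$ lies in the proper subfield $K=\{z\in F:z^{Q^s}=z\}$. So the kernel lies in $V_0\cap yK$. This set has at most $q^{-\eta}|V_0|$ elements because $V$ is an $\eta$-antifield, and again $t\geq\eta n$.

A non-zero polynomial $\sum_{j<t}c_jz^{Q^j}$ has fewer than $Q^t$ roots, so it cannot vanish on $w(V_0)$. Therefore $w,\phi(w),\ldots,\phi^{t-1}(w)$ are linearly independent over $F$. Applying powers of $\phi$, we see that the same holds for any $t$ cyclically consecutive conjugates of $w$.

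So each of the $n$ windows $\{j,\ldots,j+t-1\}\subseteq I$ contains at most $\dim N$ indices $i$ with $\phi^i(w)\in N$. Each index lies in $t$ windows. The number of such indices is therefore at most $(n/t)\dim N\leq\eta^{-1}\dim N$. \qed

\section{Proof of Proposition \ref{prop:comb}}\label{sec:comb}

We use Lemma \ref{lem:key} in two forms. Taking $w=w_0$ and $N=\langle X\rangle$ gives
\begin{equation}\label{eq:dense}
|X|\leq r(X)/\eta\qquad\text{for all }X\subseteq I.
\end{equation}
Next let $w$ be as in the lemma, and let $N$ be a random subspace whose distribution is invariant under $\phi$. The events $\phi^i(w)\in N$ all have the same probability, so
\begin{equation}\label{eq:random}
\Pr(w\in N)\leq\frac{\E\dim N}{\eta n}.
\end{equation}

We shall define a closure operation and show that it adds few points to a sparse random set. The method of treating membership in the span of a random set as a monotone Boolean function comes from the study of symmetric codes on erasure channels, as in \cite{KKM}.

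\subsection{A closure operation}
Put $\lambda=2^7\eta^{-2}$ and $G(X)=|X|-\lambda r(X)$. Rank is submodular, so
$$G(X\cup X')+G(X\cap X')\geq G(X)+G(X').$$
Suppose that $S\subseteq S'$, and that $X$ and $X'$ maximise $G$ among the supersets of $S$ and of $S'$ respectively. Then $G(X\cap X')\leq G(X)$, so $X\cup X'$ is also a maximiser for $S'$. It follows that every $S$ has a largest maximiser $\overline S$, and that $S\subseteq S'$ implies $\overline S\subseteq\overline{S'}$. This operation commutes with translations of $I$.

From $G(\overline S)\geq G(S)$ and \eqref{eq:dense} we get
$$\lambda\big(r(\overline S)-r(S)\big)\leq|\overline S|\leq r(\overline S)/\eta.$$
Since $\lambda\eta\geq2$, this gives $r(\overline S)\leq2r(S)$, and therefore
\begin{equation}\label{eq:closure}
|\overline S|\leq\frac{2|S|}{\eta},\qquad r(\overline S)-r(S)\leq\frac{2|S|}{\lambda\eta}.
\end{equation}

\subsection{The effect of one index}
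Let $S$ be a $\delta$-random subset of $I$ with $0<\delta\leq\frac12$, and let $s\neq0$. We show that
\begin{equation}\label{eq:influence}
\Pr\big(0\in\overline S\ \big|\ s\in S,\ 0\notin S\big)\leq\alpha(\delta):=\sqrt{\frac{6\delta}{\eta}}+\frac4{\lambda\eta}.
\end{equation}

Put $Y=S\cup(S-s)$ and $N=\langle Y\rangle$. The distribution of $N$ is $\phi$-invariant, and $\E\dim N\leq2\delta n$. Let $\pi$ be the probability that $w_0-cw_s\in N$ for some $c\in F$. When this happens, choose one such value $c(N)$.

Take an independent copy $N'$ of $N$. By \eqref{eq:random}, applied after conditioning on $N'$, the probability that $c(N)$ and $c(N')$ both exist and are equal is at most $2\delta/\eta$. If they both exist and differ, then $N+N'$ contains $w_s$ and hence $w_0$. By \eqref{eq:random} this has probability at most $4\delta/\eta$. So $\pi^2\leq6\delta/\eta$.

Call an index $i\in(S-s)\setminus S$ \emph{free} if $w_i\notin\langle Y\setminus\{i\}\rangle$. The vectors $w_i$ with $i$ free are independent modulo $\langle S\rangle$. So $\overline S$ contains at most $r(\overline S)-r(S)$ free indices.

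Conditioned on $s\in S$ and $0\notin S$, we may write $S=(S_0\setminus\{0\})\cup\{s\}$ with $S_0$ an unconditioned $\delta$-random set. Then $Y\setminus\{0\}\subseteq\{s\}\cup S_0\cup(S_0-s)$. So the conditional probability that $0$ is not free is at most $\pi$.

Now count the indices of $(S-s)\setminus S$ that lie in $\overline S$. By translation invariance and \eqref{eq:closure},
$$n\delta(1-\delta)\Pr\big(0\in\overline S\ \big|\ s\in S,\ 0\notin S\big)\leq n\delta(1-\delta)\pi+\frac{2\delta n}{\lambda\eta}.$$
This gives \eqref{eq:influence}.

\subsection{The closure of a sparse random set}
For $S\subseteq I\setminus\{0\}$, let $f(S)=1$ if $0\in\overline S$ and $f(S)=0$ otherwise. The function $f$ is monotone. Let $\theta(\delta)$ be its mean on a $\delta$-random subset of $I\setminus\{0\}$. Monotonicity, translation invariance and \eqref{eq:closure} give
\begin{equation}\label{eq:theta}
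\theta(\delta)\leq2\delta/\eta.
\end{equation}
By the mean value theorem we can therefore fix $\delta$ with
$$2^{-14}\eta^3\leq\delta\leq2^{-13}\eta^3,\qquad\theta'(\delta)\leq4/\eta.$$

For this $\delta$, put $\Delta_s=\E(f\mid s\in S)-\E(f\mid s\notin S)$. Then $0\leq\Delta_s\leq\alpha(\delta)$ by \eqref{eq:influence}, and $\sum_s\Delta_s=\theta'(\delta)$ by the Margulis--Russo formula. Expand $f$ in the orthonormal $\delta$-biased Fourier basis (see \cite[Chapter 8]{OD} for these notions). We have
$$\widehat f(\emptyset)=\theta(\delta),\qquad\sum_J\widehat f(J)^2=\theta(\delta),\qquad\sum_s\widehat f(\{s\})^2=\delta(1-\delta)\sum_s\Delta_s^2\leq\frac{4\delta\alpha(\delta)}{\eta}.$$

Put $\rho=\eta/16$ and $\sigma=\rho\delta$. Form $S'$ from $S$ by keeping each coordinate with probability $\rho$ and resampling it otherwise. The kept elements of $S$ form a $\sigma$-random set that lies in both $S$ and $S'$. Since $f$ is monotone,
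$$\theta(\sigma)\leq\E f(S)f(S')=\sum_J\rho^{|J|}\widehat f(J)^2\leq\theta(\delta)^2+\frac{4\rho\delta\alpha(\delta)}{\eta}+\rho^2\theta(\delta).$$
Dividing by $\sigma$ and using \eqref{eq:theta}, we obtain
\begin{equation}\label{eq:sparse}
\frac{\theta(\sigma)}{\sigma}\leq\frac{64\delta}{\eta^3}+4\sqrt{\frac{6\delta}{\eta^3}}+\frac{16}{\lambda\eta^2}+\frac{2\rho}{\eta}\leq\frac1{128}+\frac18+\frac18+\frac18<\frac25.
\end{equation}

\subsection{Choosing $S$}
Now let $S$ be a $\sigma$-random subset of $I$. By \eqref{eq:sparse}, $\E|\overline S|\leq\frac75\sigma n$. The rank $r(S)$ is at least the number of $i\in S$ with $w_i\notin\langle S\setminus\{i\}\rangle$. By \eqref{eq:random},
$$\Pr\big(w_0\in\langle S\setminus\{0\}\rangle\big)\leq\Pr\big(w_0\in\langle S\rangle\big)\leq\sigma/\eta\leq2^{-17},$$
and the first of these events is independent of whether $0\in S$. Hence $\E r(S)\geq(1-2^{-17})\sigma n$. We can therefore fix $S$ with
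$$2r(S)-|\overline S|\geq\sigma n/2\geq2^{-19}\eta^4n.$$

Let $X\supseteq S$. Then $|X|-\lambda r(X)\leq G(\overline S)\leq|\overline S|-\lambda r(S)$, and so
$$\big(2r(X)-|X|\big)+\lambda\big(r(X)-r(S)\big)\geq2r(S)-|\overline S|\geq2^{-19}\eta^4n.$$
Since $1+\lambda\leq2^8\eta^{-2}$, one of the two bracketed quantities is at least $2^{-27}\eta^6n=4\gamma n$. \qed

\section{Lemmata for proving Proposition \ref{prop:geom}}\label{sec:lemmata}

All varieties from now on are over $\overline k$. Besides Poincar\'e duality, proper base change and the K\"unneth formula, we need four known results.

\subsection{Vanishing and restriction}

\begin{lemma}[Artin vanishing {\cite[\S4.1]{BBD}}]\label{lem:artin}
If $\mathcal P$ is a perverse sheaf on an affine variety $Y$, then $H^a(Y,\mathcal P)=0$ for $a>0$ and $H^a_c(Y,\mathcal P)=0$ for $a<0$. If $\mathcal M$ is lisse on a smooth variety of dimension $r$, then $\mathcal M[r]$ is perverse, and so is $Rj_*\mathcal M[r]$ for an affine open immersion $j$.
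\end{lemma}

\begin{lemma}[Weak Lefschetz, due to Deligne; see {\cite[Corollary 3.4.1]{Ka93}}]\label{lem:lefschetz}
Let $\mathcal M$ be lisse on a non-empty affine open set $Y\subseteq\Aff^m$, and let $H$ be a general hyperplane. Then $H^a(Y,\mathcal M)\to H^a(Y\cap H,\mathcal M)$ is bijective for $a<m-1$ and injective for $a=m-1$.
\end{lemma}

\begin{lemma}[Contraction {\cite[Lemme 6.1]{Ve}}]\label{lem:contraction}
Let $\mathcal G$ be a bounded constructible complex on a vector space $E$. Suppose that it is equivariant for the action $(t,v)\mapsto t^mv$ of $\Gm$, where $m\geq1$ is prime to $p$. Then the restriction map $R\Gamma(E,\mathcal G)\to\mathcal G_0$ to the stalk at the origin is an isomorphism.
\end{lemma}

\subsection{Euler characteristics}
We write $\Eu$ for the Euler characteristic, which is the same with or without compact supports.

\begin{lemma}[See \cite{Il}]\label{lem:euler}
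If a lisse rank one sheaf $\mathcal M$ on a smooth variety $Y$ has finite order prime to $p$, then $\Eu(Y,\mathcal M)=\Eu(Y)$.
\end{lemma}

\section{Proof of Proposition \ref{prop:geom}}\label{sec:geom}

\subsection{Structure of the proof}
For $X\subseteq I$, let $\cL_X$ be the restriction of $\boxtimes_{i\in X}\cL_i$ to $U_X$. Define
$$h(X)=\min\{a:H^a(U_X,\cL_X)\neq0\},$$
with $h(X)=\infty$ if all of these groups vanish. We deduce the proposition from three claims, and prove the claims afterwards.

The first is the cohomological form of the P\'olya--Vinogradov bound.

\begin{claim}\label{claim:pv}
For every $X\subseteq I$ we have $h(X)\geq2r(X)-|X|$.
\end{claim}

The second allows us to discard coordinates while keeping a prescribed set of them. Its proof follows the use of Artin vanishing for hyperplane arrangements by Cohen, Dimca and Orlik \cite{CDO}, with a linear space of large codimension in place of their single hyperplane.

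\begin{claim}\label{claim:localise}
If $S\subseteq X$ and $h(X)<r(X)-r(S)$, then there is a set $X'$ with $S\subseteq X'\subsetneq X$ and $h(X')\leq h(X)$.
\end{claim}

The third is proved by the method of linear sections and Euler characteristics, as in \cite{Ka01}.

\begin{claim}\label{claim:betti}
For $1\leq a\leq d$ we have $\dim H^a(U,\cL)\leq2\sum_{i=0}^a\binom{Dn}{i}$.
\end{claim}

\subsection{Proof of Proposition \ref{prop:geom}, assuming claims}
Suppose that $H^a(U,\cL)\neq0$, so that $h(I)\leq a$. Given $S$, choose $X\supseteq S$ minimal subject to $h(X)\leq a$. Claim \ref{claim:localise} gives $r(X)-r(S)\leq a$, and Claim \ref{claim:pv} gives $2r(X)-|X|\leq a$. This proves the first part.

The second part follows from Claim \ref{claim:betti}, the inequality $\sum_{i\leq a}\binom Mi\leq(3M/a)^a$ for $1\leq a\leq M$, and Lemma \ref{lem:artin}.

\subsection{Proof of Claim \ref{claim:pv}}
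By duality it is enough to show that $H^j_c(U_X,\cL_X^\vee)=0$ for $j>|X|$.

Put $\Omega=\prod_{i\in X}(\Aff^1\setminus\Sigma_i)$ and $\nu=|X|-r(X)$. Choose affine-linear equations $f_1=\cdots=f_\nu=0$ for $\mathbf V_X$ in $\Aff^X$. Let $\mathcal A$ be a non-trivial Artin--Schreier sheaf on $\Aff^1$. On $\Omega\times\Aff^\nu$, with coordinates $(x,y)$, consider
$$\mathcal G=\Big(\bigotimes_{i\in X}\cL_i^\vee(x_i)\Big)\otimes\mathcal A\big(y_1f_1(x)+\cdots+y_\nu f_\nu(x)\big).$$
Its direct image with compact supports on $\Omega$ vanishes outside $U_X$, and on $U_X$ it is $\cL_X^\vee[-2\nu]$. So
$$H^j_c(U_X,\cL_X^\vee)\cong H_c^{j+2\nu}(\Omega\times\Aff^\nu,\mathcal G).$$

Now project to $\Aff^\nu$ instead. By the K\"unneth formula, the compactly supported cohomology of a fibre has the form
$$\bigotimes_{i\in X}H_c^*\big(\Aff^1\setminus\Sigma_i,\ \cL_i^\vee\otimes\mathcal A(c_ix)\big),\qquad c_i\in\overline k.$$
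Each of these sheaves has rank one and is ramified at some point of $\Sigma_i$. Its compactly supported cohomology on the affine curve $\Aff^1\setminus\Sigma_i$ therefore lies in degree one. So the cohomology of every fibre lies in degree $|X|$. The Leray spectral sequence gives $H_c^m(\Omega\times\Aff^\nu,\mathcal G)=0$ for $m>|X|+2\nu$, as required. \qed

\subsection{Proof of Claim \ref{claim:localise}}
Put $r=r(X)$ and $a=h(X)$. For $Y\subseteq X$, let $E_Y$ be the linear span of $\{1\}\times\mathbf V_Y$ in $\Aff^1\times\Aff^Y$. It has dimension $r(Y)+1$, and we write $u$ and $x_i$ $(i\in Y)$ for its coordinate functions. Let $P$ be the projective space of lines in $E_X$. Let $j:U_X\to P$ be the inclusion, and put $\cF=Rj_*\cL_X$. Then $H^a(P,\cF)\neq0$.

\subsubsection{Finding a non-zero stalk}
Consider the linear subspace at infinity
$$Z=\{u=0\text{ and }x_i=0\text{ for all }i\in S\}\subseteq P.$$
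It is cut out by $r(S)+1$ linear forms, so $P\setminus Z$ is a union of $r(S)+1$ affine open sets. By Lemma \ref{lem:artin}, $\cF$ has no compactly supported cohomology in degrees below $r$ on any intersection of these sets. The Mayer--Vietoris spectral sequence then gives
$$H^b_c(P\setminus Z,\cF)=0\qquad\text{for }b<r-r(S).$$
Since $a<r-r(S)$, the restriction map $H^a(P,\cF)\to H^a(Z,\cF)$ is injective. So there are a closed point $z\in Z$ and an integer $b\leq a$ with $H^b(\cF_z)\neq0$.

Let $X'=\{i\in X:x_i(z)=0\}$. This set contains $S$. It is not the whole of $X$, because $u(z)=0$ and some coordinate of $z$ is non-zero. It remains to show that $\cF_z$ has no cohomology in degrees below $h(X')$.

\subsubsection{Computing the stalk}
Choose $i_0\in X\setminus X'$. Regard the chart $E=\{x_{i_0}=1\}$ of $P$ as a vector space with origin $z$. Then $E$ is identified with the quotient of $E_X$ by the line $z$, and $(u,(x_i)_{i\in X'})$ defines a surjective linear map $E\to E_{X'}$. On $U_X\cap E$ we have
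$$\cL_X=\bigotimes_{i\in X}\bigotimes_{\beta\in\Sigma_i}\cK_{i,\beta}\Big(\frac{x_i-\beta u}{u}\Big).$$
If $i\notin X'$ then $x_i-\beta u$ is invertible near $z$, so $\cK_{i,\beta}(x_i-\beta u)$ is trivial on an \'etale neighbourhood of $z$. Hence $\cF_z$ is isomorphic to the stalk at the origin of $Rj'_*\mathcal M$, where $j'$ is the inclusion in $E$ of the cone
$$C=\{u\neq0\text{ and }x_i\neq\beta u\text{ for all }i\in X',\ \beta\in\Sigma_i\},$$
and where
$$\mathcal M=\cK(u)\otimes\bigotimes_{i\in X'}\cL_i(x_i/u)$$
for some Kummer sheaf $\cK$.

Let $m$ be the order of $\cK$. Then $\mathcal M$ is equivariant under scaling by $m$th powers, and so is $Rj'_*\mathcal M$. Lemma \ref{lem:contraction} gives $\cF_z\cong R\Gamma(C,\mathcal M)$.

Split the linear map $E\to E_{X'}$, and let $e$ be the dimension of its kernel. The functions $u$ and $x_i/u$ $(i\in X')$, together with coordinates on the kernel, give
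$$C\cong\Gm\times U_{X'}\times\Aff^e,\qquad\mathcal M\cong\cK\boxtimes\cL_{X'}\boxtimes\overline{\mathbb{Q}}_\ell.$$
By the K\"unneth formula, $R\Gamma(C,\mathcal M)$ has no cohomology in degrees below $h(X')$. So $h(X')\leq b\leq a$. \qed

\subsection{Proof of Claim \ref{claim:betti}}
Put $Y_d=U$, and let $Y_{m-1}$ be a general hyperplane section of $Y_m$ for $1\leq m\leq d$. Thus $Y_m$ is the complement of at most $Dn$ hyperplanes in $\Aff^m$. Write
$$b_i=\dim H^i(U,\cL),\qquad t_m=\dim H^m(Y_m,\cL).$$
Lemma \ref{lem:lefschetz} gives $t_m\geq b_m$, and $\dim H^i(Y_m,\cL)=b_i$ for $i<m$. With Lemmata \ref{lem:artin} and \ref{lem:euler}, this shows that
$$\Eu(Y_m)=\sum_{i<m}(-1)^ib_i+(-1)^mt_m.$$
Therefore
$$(-1)^a\big(\Eu(Y_a)-\Eu(Y_{a-1})\big)=t_a+t_{a-1}-b_{a-1}\geq b_a.$$

Let $\Phi(M,m)$ be the largest absolute value of the Euler characteristic of the complement of at most $M$ hyperplanes in $\Aff^m$. Then $\Phi(0,m)=\Phi(M,0)=1$. Deleting one hyperplane and restricting to it gives
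$$\Phi(M,m)\leq\Phi(M-1,m)+\Phi(M-1,m-1),$$
so $\Phi(M,m)\leq\sum_{i\leq m}\binom Mi$. Since $b_a\leq\Phi(Dn,a)+\Phi(Dn,a-1)$, the claim follows. \qed

\end{document}
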